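\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title[Fluctuations of localized eigenfunctions]{On the fluctuations of localized eigenfunctions of the Harper equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $\lambda>1$, Diophantine $\alpha$ and non-resonant $\theta$, the eigenfunctions of the Harper equation $\psi_{n+1}+\psi_{n-1}+2\lambda\cos(2\pi(\theta+n\alpha))\psi_n=E\psi_n$ decay like $\lambda^{-|n|}$ up to a subexponential factor. We describe this factor in terms of Sudler products. For the Golden Ratio and $\theta=0$ we obtain $\lambda^{F_k}|\psi_{F_k}|\to 0.1725\ldots\cdot|\psi_0|$ along the Fibonacci numbers, for every $\lambda>1$. This proves the universality conjectured by Ketoja and Satija in 1995. We also show that Koch's scaling limits of the transfer matrices, so far known for large $\lambda$, exist for all $\lambda>1$ and all quadratic irrationals. Both results come from a normal form: an analytic $2\times2$ cocycle with distinct Lyapunov exponents over a Diophantine rotation is conjugate, continuously on Diophantine sets, to a diagonal cocycle whose leading entry is a trigonometric polynomial with real zeros.
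\end{abstract}

\maketitle

\section{Introduction and statement of results}

For $\lambda>0$ and real $\alpha,\theta,E$, the Harper equation, or almost Mathieu equation, is
\begin{equation}\label{harper}
\psi_{n+1}+\psi_{n-1}+2\lambda\cos\big(2\pi(\theta+n\alpha)\big)\psi_n=E\psi_n,\qquad n\in\Z.
\end{equation}
Throughout, $\alpha$ is Diophantine, that is, $\|k\alpha\|\gs\gamma_0|k|^{-\tau}$ for some $\gamma_0>0$, $\tau\gs1$ and all integers $k\neq0$. For $\lambda>1$ the Lyapunov exponent equals $\log\lambda$ on the spectrum \cite{BJ}, and Jitomirskaya \cite{J} proved that for almost every $\theta$ there is a complete system of exponentially decaying eigenfunctions; see \cite{JKS} for the phase $\theta=0$. Jitomirskaya and Liu \cite{JL} determined the size of the eigenfunctions up to a factor $e^{o(n)}$, for a much larger class of frequencies.

This paper is about the factor $e^{o(n)}$. Let $\phi=(\sqrt5-1)/2$ and let $F_k$ be the Fibonacci numbers. Ketoja and Satija \cite{KS} computed the \emph{fluctuations} $\eta_n=\lambda^{|n|}\psi_n$ for $\alpha=\phi$. Their numerical results and a formal renormalization argument led them to the following predictions.
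\begin{enumerate}
\item[(i)] At the band edges, where $\theta\in\{0,1/2\}$, the ratio $|\eta_{F_k}/\eta_0|$ tends to the same number $0.172586\ldots$ for all $\lambda>1$.
\item[(ii)] At the band centre, where $\theta=1/4$, it tends to a $3$--cycle independent of $\lambda$.
\item[(iii)] A next-nearest-neighbour coupling below a threshold does not change the limit in (i). Above the threshold the behaviour is different, but still independent of $\lambda$.
\end{enumerate}
The renormalization equations obtained by formally putting $\lambda=\infty$ were analysed rigorously by Mestel, Osbaldestin and Winn \cite{MOW} and by Mestel and Osbaldestin \cite{MO}. Koch \cite{Koch} proved a related statement on transfer matrices for sufficiently large $\lambda$ (Theorem B below). To our knowledge, the universality in the whole range $\lambda>1$ has remained open.

We prove it for a wider class of equations. Let $t\not\equiv0$ and $v$ be even real-analytic functions on $\T=\R/\Z$, let $E\in\R$, and consider
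\begin{equation}\label{jacobi}
t_{n+1}\psi_{n+1}+t_n\psi_{n-1}+v(\theta+n\alpha)\psi_n=E\psi_n,\qquad t_n=t\big(\theta+(n-\tfrac12)\alpha\big),
\end{equation}
with transfer matrix
\begin{equation}\label{transfer}
A(z)=\begin{pmatrix}E-v(z)&-t(z-\alpha/2)^2\\1&0\end{pmatrix}.
\end{equation}
For any analytic $A:\T\to\C^{2\times2}$ with $\det A\not\equiv0$ we write $A_n(z)=A(z+(n-1)\alpha)\cdots A(z)$ and
\[
L_1(y)=\lim_{n\to\infty}\frac1n\int_\T\log|A_n(x+iy)|\,dx,\qquad L_2(y)=\int_\T\log|\det A(x+iy)|\,dx-L_1(y).
\]
We abbreviate $L_j=L_j(0)$. The function $L_1(y)$ is convex, and we denote its right and left derivatives at $0$ by $2\pi\omega_+$ and $2\pi\omega_-$. If $A$ is real, then $\omega:=\omega_+=-\omega_-$ is Avila's acceleration \cite{Av}. For \eqref{jacobi} we put
\[
\mm=\int_\T\log|t(x)|\,dx,\qquad L=L_1-\mm=\frac{L_1-L_2}{2},\qquad Q_N=e^{-N\mm}|t_1\cdots t_N|,
\]
so that $L$ is the usual Lyapunov exponent. Finally, let $p_k/q_k$ be the convergents of $\alpha$, and define the shifted and the ordinary Sudler product by
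\[
P_N(\alpha,z)=\prod_{j=1}^N\big|2\sin\pi(z+j\alpha)\big|,\qquad P_N(\alpha)=P_N(\alpha,0).
\]

\begin{thm}\label{thm_eigen}
Assume that $L>0$ and $\omega\ls1$. Let $\theta$ be such that $t_n\neq0$ for all $n\in\Z$ and
\begin{equation}\label{theta_cond}
\inf_{j\gs1}j^K\|2\theta+j\alpha\|>0\quad\text{for some }K.
\end{equation}
Then every polynomially bounded solution of \eqref{jacobi} satisfies, for every $n\in\Z$,
\begin{equation}\label{main_limit}
\lim_{k\to\infty}\;e^{q_kL}\,\frac{P_{q_k}(\alpha)\,P_{q_k}(\alpha,2\theta)}{Q_{q_k}}\;|\psi_{q_k+n}|=|\psi_n|.
\end{equation}
\end{thm}

Thus the whole eigenfunction reappears around the site $q_k$, with an explicit amplitude. Note that \eqref{theta_cond} allows $\theta=0$. The proof gives a formula for $\psi_n$ at every site $n\gs0$, see \eqref{exact}.

The generalized Harper equation of \cite{KS} is the case $t(x)=1+g\cos2\pi x$, $v(x)=2\lambda\cos2\pi x$ with $g\gs0$, and \eqref{harper} corresponds to $g=0$. Here the entries of $A_n$ are trigonometric polynomials of degree at most $n+1$, so $\omega\ls1$ by convexity. Moreover, $L>0$ in the localized phase $\lambda>\max\{1,g\}$, see \cite{JKS,JM}. Verschueren and Mestel \cite{VM} proved that the limit $C_1=\lim_{k\to\infty}P_{F_k}(\phi)=2.407\ldots$ exists.

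\begin{corollary}\label{cor_KS}
Let $\alpha=\phi$ and $\lambda>\max\{1,g\}$. Let $\psi$ be an eigenfunction of the generalized Harper equation with $\psi_0=1$, and put $\eta_n=e^{|n|L}\psi_n$.
\begin{enumerate}
\item[(i)] If $g<1$ and $\theta\in\{0,1/2\}$, then $|\eta_{F_k}|\to C_1^{-2}=0.1725\ldots$.
\item[(ii)] If $g<1$ and $\theta=1/4$, then $|\eta_{F_k}|$ converges along each residue class of $k$ modulo $3$. The three limits are positive and independent of $\lambda$, $g$ and $E$.
\item[(iii)] If $g=-1/\cos(2\pi r)\gs1$, $\theta\in\{0,1/2\}$ and no $t_n$ vanishes, then
\[
|\eta_{F_k}|=\big(C_1^{-2}+o(1)\big)\,P_{F_k}\big(\phi,\theta-\tfrac\phi2+r\big)\,P_{F_k}\big(\phi,\theta-\tfrac\phi2-r\big).
\]
For rational $r$ this sequence tends to a cycle.
\end{enumerate}
\end{corollary}

\subsection{Extreme values of the fluctuations}
In \cite{KS} it is taken for granted that $\eta_n$ is bounded. This turns out to depend delicately on $\alpha$, through the following result.

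\medskip\noindent
{\bf Theorem A} (Aistleitner, Technau and Zafeiropoulos \cite{ATZ}; Hauke \cite{Hauke}).
Let $\alpha=[0;b,b,\ldots]$. Then $C_b=\lim_{k\to\infty}P_{q_k}(\alpha)$ exists and is positive. Moreover, $\liminf_{N\to\infty}P_N(\alpha)$ equals $C_b$ if $b\ls5$, and $0$ if $b\gs6$.
\medskip

The existence of $C_b$ and the threshold are from \cite{ATZ}, and the value of the lower limit for $b\ls5$ is from \cite{Hauke}.

\begin{thm}\label{thm_extreme}
Let $\lambda>1$ and $\theta=0$, let $\alpha$ be badly approximable, and let $\psi\neq0$ be an eigenfunction of \eqref{harper}.
\begin{enumerate}
\item[(i)] We have $\psi_n=\Oh(\lambda^{-|n|})$ if and only if $\liminf_{N\to\infty}P_N(\alpha)>0$.
\item[(ii)] For $\alpha=[0;b,b,\ldots]$ this happens if and only if $b\ls5$, and then
\[
\limsup_{n\gs1,\ \|n\alpha\|\to0}\lambda^n|\psi_n|=\lim_{k\to\infty}\lambda^{q_k}|\psi_{q_k}|=C_b^{-2}|\psi_0|.
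\]
\end{enumerate}
\end{thm}

\subsection{Transfer matrices}
The rotation number $\rho\in[0,1/2]$ of an energy $E$ in \eqref{harper} is defined by writing the integrated density of states as $1-2\rho$. Koch singled out a class of rotation numbers, called positive periodic, all of which satisfy $\rho\in\Q(\phi)$ and $2\rho\notin\Z+\Z\phi$.

\medskip\noindent
{\bf Theorem B} (Koch \cite{Koch}).
Let $\alpha=\phi$, let $\rho$ be positive periodic, and let $\lambda$ be sufficiently large. At the energy with rotation number $\rho$, suitable positive multiples of the transfer matrices
\begin{equation}\label{symmetric}
A_{q_k}\Big(\frac{\varepsilon}{q_k}-\frac{(q_k-1)\alpha}{2}\Big)
\end{equation}
of \eqref{harper} converge along an arithmetic progression of indices $k$, locally uniformly in $\varepsilon\in\C$. The limit is a non-zero scalar entire function, independent of $\lambda$, times a constant matrix of rank one.
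\medskip

Koch expected this to hold for all $\lambda>1$ and all quadratic irrationals, and he suggested that the normalizing factors can be taken purely exponential. We confirm all three statements. Like Theorem \ref{thm_eigen}, they follow from a general normal form. Write $e(z)=e^{2\pi iz}$, and for given $\theta_1,\ldots,\theta_\nu\in\T$ and $K>0$ let
\[
\Delta_K^+(z)=\prod_{i=1}^\nu\inf_{j\gs0}(1+j)^K\|z+j\alpha-\theta_i\|,\qquad
\Delta_K^-(z)=\prod_{i=1}^\nu\inf_{j\gs1}j^K\|z-j\alpha-\theta_i\|.
\]
The sets $\{\Delta_K^\pm\gs\gamma\}$ are closed, and for $K>1$ both functions are positive almost everywhere on $\T$.

\begin{thm}\label{thm_normal}
Let $A:\T\to\C^{2\times2}\setminus\{0\}$ be analytic with $\det A\not\equiv0$ and $L_1>L_2$, and put $\nu=\omega_+-\omega_-$. Then there exist $\delta>0$, a trigonometric polynomial
\begin{equation}\label{def_d}
d(z)=c\,e(-\omega_+z)\prod_{i=1}^\nu\big(1-e(z-\theta_i)\big),\qquad|c|=e^{L_1},\quad\theta_1,\ldots,\theta_\nu\in\T,
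\end{equation}
a row vector $S(z)$ and a column vector $U(z)$, both $1$--periodic and holomorphic for $0<|\im z|<\delta$, with the following properties.
\begin{enumerate}
\item[(i)] $S(z+\alpha)A(z)=d(z)S(z)$, \ $A(z)U(z)=d(z)U(z+\alpha)$ \ and \ $S(z)U(z)=1$.
\item[(ii)] For all $K,\gamma>0$, the function $S$ extends continuously to the part of $\{\Delta_K^+\gs\gamma\}$ in $|\im z|<\delta$, and $|S|=\Oh_K(1/\Delta_K^+)$. The same holds for $U$ with $\Delta_K^-$.
\item[(iii)] If $x\in\T$, $\Delta_K^+(x)>0$ and $\det A(x+n\alpha)\neq0$ for all $n\gs0$, then $S(x)\neq0$.
\end{enumerate}
\end{thm}

We call the $\theta_i$ \emph{phases} of $A$. Put $V=(-S_2,S_1)^{\top}$ and $d_n(z)=\prod_{j=0}^{n-1}d(z+j\alpha)$. The matrix $B=(U,V)$ has determinant $1$, and $S$ is the first row of $B^{-1}$. Hence (i) gives
\begin{gather}
d(z)A(z)V(z)=\det A(z)\,V(z+\alpha),\label{V_eq}\\
A_n(z)=B(z+n\alpha)\begin{pmatrix}d_n(z)&0\\0&\det A_n(z)/d_n(z)\end{pmatrix}B(z)^{-1}.\label{diagonal}
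\end{gather}
On the real line, $|d_n|$ is $e^{nL_1}$ times a product of $\nu$ shifted Sudler products.

\begin{thm}\label{thm_koch}
Let $\alpha$ be a quadratic irrational.
\begin{enumerate}
\item[(i)] Let $A$ in Theorem \ref{thm_normal} be real, with phases $\theta_i\in\Q(\alpha)$. Let $x\in\Q(\alpha)$ satisfy $x-\theta_i\notin\Z+\Z\alpha$ for all $i$. Then there is $J\gs1$ such that along every residue class of $k$ modulo $J$,
\[
e^{-q_kL_1}A_{q_k}(x+\varepsilon/q_k)\to G(\varepsilon)\,U(x)S(x)
\]
locally uniformly in $\varepsilon\in\C$. The number $J$ and, up to sign, the entire function $G\not\equiv0$ depend only on $\alpha$, $x$, the phases and the residue class.
\item[(ii)] The conclusion of Theorem B holds for every $\lambda>1$ and every rotation number $\rho\in\Q(\alpha)$ with $2\rho\notin\Z+\Z\alpha$, with the normalizing factors $\lambda^{-q_k}$.
\end{enumerate}
\end{thm}

Theorem \ref{thm_normal} rests on the theory of complexified cocycles \cite{Av,AJS} and on a study of the zeros of an entry of $A_n$. For Schr\"odinger operators such zeros were investigated by Goldstein and Schlag \cite{GS}, and Han and Schlag \cite{HS} related their number to the acceleration. The closest result known to us is due to Ge and Jitomirskaya \cite{GJ}. Using Aubry duality, they show that outside a set of Hausdorff dimension zero, an energy in the spectrum with $L>0$ is an eigenvalue for exactly $2\omega$ phases modulo the rotation, and that the eigenfunctions have size $e^{-L|n|+o(n)}$. They obtain their phases by matching consecutive scales modulo the rotation, as we do in Step 5 below. What is new here is the conjugacy \eqref{diagonal}, which holds at every such energy and loses no subexponential factor.

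\subsection{Directions for further research}
Our proof uses only super-polynomial error bounds. Exponential ones should extend Theorem \ref{thm_normal} to all $\alpha$ with $\log q_{k+1}=o(q_k)$. Koch's theorem also covers small perturbations of \eqref{harper} with prescribed rotation number. To recover this part from Theorem \ref{thm_koch} (i), one would have to relate the phases of a general real cocycle to its rotation number, which we do only for \eqref{harper}. Finally, our estimates are not uniform as $\lambda\to1$, and it would be interesting to describe the crossover to the critical case.

\subsection{Notation}
We write $\|z\|$ for the distance of $z\in\C$ from $\Z$, and $|\cdot|$ for the Euclidean norm and the operator norm. The letter $y$ denotes $\im z$. We put $\ell(z)=1-e(z)$, so that $|\ell(z)|\asymp\|z\|$ for $|y|\ls1$, and $|\ell(x)|=|2\sin\pi x|$ for real $x$. A sequence $\epsilon_m$ is called \emph{negligible} if $\epsilon_m=\Oh(m^{-K})$ for every $K$. The tails $\sum_{n\gs m}\epsilon_n$ of a negligible sequence are again negligible.

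\section{Preliminaries}

\subsection{Continued fractions}
For the following facts we refer to \cite{KN}. Put $\kappa_k=q_k|q_k\alpha-p_k|<1$ and $\beta_k=q_{k-1}/q_k$. From $p_kq_{k-1}-p_{k-1}q_k=(-1)^{k+1}$ we get
\begin{equation}\label{cf}
(-1)^kq_k(q_k\alpha-p_k)=\kappa_k,\qquad(-1)^kq_k(q_{k-1}\alpha-p_{k-1})=\kappa_k\beta_k-1.
\end{equation}
Since $\alpha$ is Diophantine, any $n$ consecutive points of an orbit of the rotation by $\alpha$ have discrepancy $\Oh(n^{-\sigma})$ for some $\sigma\in(0,1)$.

Let $\alpha$ be a quadratic irrational and $M\gs1$. Then the partial quotients and the pairs $(p_k,q_k)\bmod M$ are eventually periodic. We call a common period of the two sequences an \emph{$M$--period}. Along a residue class modulo an $M$--period, $\kappa_k$ converges and $\beta_k$ converges to an irrational number. For $x\in\Q(\alpha)$, multiplication by a common denominator shows that
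\begin{equation}\label{rational_dioph}
\|x+j\alpha\|\gg(1+|j|)^{-1}\qquad\text{whenever }x+j\alpha\notin\Z.
\end{equation}

\subsection{Shifted Sudler products}
Lubinsky \cite{Lub} proved that for badly approximable $\alpha$ there is $C_0\gs2$ with
\begin{equation}\label{lubinsky}
N^{-C_0}\ll P_N(\alpha)\ll N^{C_0}.
\end{equation}
For Diophantine $\alpha$ we need two simple estimates.

\begin{lem}\label{lem_lower}
Fix $K$. If $|y|\ls1$ and $\|z+j\alpha\|\gs n^{-K}$ for $1\ls j\ls n$, then $P_n(\alpha,z)\gs e^{-o(n)}$, uniformly in $z$.
\end{lem}

\begin{proof}
The function $x\mapsto\max\{\log|2\sin\pi(x+iy)|,-K\log n\}$ has non-negative integral and variation $\Oh(\log n)$. Its sum over the points $\operatorname{Re}z+j\alpha$ equals $\log P_n(\alpha,z)$. By Koksma's inequality this sum is at least $-\Oh(n^{1-\sigma}\log n)$.
\end{proof}

\begin{lem}\label{lem_product}
Let $\epsilon_j\gs0$ be negligible and $K>0$. Then, uniformly for $|y|\ls1$,
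\[
\prod_{j\gs0}\Big(1+\frac{\epsilon_j}{\|z+j\alpha\|}\Big)\ll\Big(\inf_{j\gs0}(1+j)^K\|z+j\alpha\|\Big)^{-1}.
\]
\end{lem}

\begin{proof}
We may assume that the infimum is positive. Put $M=K+\tau+1$ and call $j$ \emph{close} if $\|z+j\alpha\|<\frac{\gamma_0}2(1+j)^{-M}$. The indices which are not close contribute a bounded factor. As the infimum is at most $2$, we are done if there is no close index. Otherwise let $j_1<\cdots<j_s$ be the close indices; there are finitely many since $M>K$. For $r<s$ we have
\[
\|z+j_r\alpha\|\gs\|(j_{r+1}-j_r)\alpha\|-\|z+j_{r+1}\alpha\|\gs\tfrac{\gamma_0}2(1+j_{r+1})^{-\tau}.
\]
The factor of a close index $j$ is $\Oh\big((1+j)^{-M}/\|z+j\alpha\|\big)$. So the close indices contribute at most
\[
\frac1{\|z+j_s\alpha\|}\prod_{r=1}^sC(1+j_r)^{-K-1}\ll\frac{1}{(1+j_s)^K\|z+j_s\alpha\|},
\]
because $C(1+j)^{-K-1}\ls1$ for all but boundedly many $j$.
\end{proof}

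\subsection{Limit function}
For $x=0$ the following limit function goes back to \cite{ATZ}. We use the method of \cite{AB}, as presented in \cite{Hauke}, with an additional shift. Related limits are constructed in \cite{Koch,MOW}.

\begin{lem}\label{lem_limit}
Let $\alpha$ be a quadratic irrational and $x=(u+w\alpha)/M$ with $u,w\in\Z$. Along every residue class of $k$ modulo an $M$--period, the functions
\[
G_k(\varepsilon)=\prod_{j=1}^{q_k}\ell\Big((-1)^k(x+j\alpha)+\frac{\varepsilon}{q_k}\Big)
\]
converge locally uniformly on $\C$ to an entire function which is not identically zero. If $x+j\alpha\notin\Z$ for all $j\gs1$, then the limit of $|G_k(0)|=P_{q_k}(\alpha,x)$ is positive.
\end{lem}

\begin{proof}
Let $k$ be large in the given class and write $q=q_k$. For $i,j\in\Z$ define $s_1,s_2$ by
\[
(j+w/M,\;i-u/M)=s_1(q_k,p_k)+s_2(q_{k-1},p_{k-1}).
\]
The change of basis is unimodular and constant modulo $M$. So $(s_1,s_2)$ runs through a coset $(s_1^0+\Z)\times(s_2^0+\Z)\subset\Q^2$ which does not depend on $k$. By \eqref{cf},
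\[
(-1)^kq\,(x+j\alpha-i)=-s_2+\kappa_k\xi,\qquad\xi=s_1+s_2\beta_k=\frac{j+w/M}{q}.
\]
For every $s_2$ there is exactly one $s_1$ with $1\ls j\ls q$, namely the one with $0<\xi-w/(Mq)\ls1$. Replacing $i$ by $i+1$ changes $s_2$ by $\pm q$. We can therefore index the factors of $G_k$ by $n=s_2^0-s_2\in(-q/2,q/2]$. Denote the corresponding value of $\xi$ by $\xi_n$, and put $r_n=\kappa_k(\xi_n-\frac12)$ and $\varepsilon'=\varepsilon-s_2^0+\kappa_k/2$. Since $\prod_n\ell((n+\varepsilon')/q)=\ell(\varepsilon')$, we get
\begin{equation}\label{G_k}
G_k(\varepsilon)=\ell(\varepsilon')\prod_{-q/2<n\ls q/2}\frac{\ell\big((n+\varepsilon'+r_n)/q\big)}{\ell\big((n+\varepsilon')/q\big)}.
\end{equation}

For fixed $n$ the number $s_1$ is eventually independent of $k$. This is clear if $s_2=0$, and otherwise it holds because $s_1+s_2\lim\beta_k$ is irrational. Hence each $r_n$ converges. So does $\varepsilon'$, and the part of \eqref{G_k} consisting of $\ell(\varepsilon')$ and the factors with $|n|\ls n_0$ converges locally uniformly to
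\begin{equation}\label{head}
\ell(\varepsilon')\prod_{|n|\ls n_0}\frac{n+\varepsilon'+r_n}{n+\varepsilon'},
\end{equation}
with $\varepsilon'$ and $r_n$ replaced by their limits.

Now let $\varepsilon$ be bounded and $n_0$ large. The logarithm of a factor with $|n|>n_0$ is
\[
\frac{\pi r_n}{q}\Big(\cot\frac{\pi n}q+i\Big)+\Oh(n^{-2}).
\]
Modulo $1$, the $\xi_n$ form an orbit of the rotation by $-\beta_k$, which has bounded partial quotients. The standard discrepancy estimate \cite{KN} shows that a sum of $m\ls q$ consecutive $r_n$ is $\Oh(\log(m+1))$. By partial summation, the factors with $|n|>n_0$ have product $1+\Oh(n_0^{-1}\log n_0)$, uniformly in $k$. This proves the convergence. It also shows that on a bounded set the limit has the same zeros as \eqref{head}, namely the zeros of the numerators $n+\varepsilon'+r_n$. At $\varepsilon=0$ the modulus of such a numerator is a limit of numbers $q\|x+j\alpha\|$ with $1\ls j\ls q$, so the last claim follows from \eqref{rational_dioph}.
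\end{proof}

\subsection{Analytic cocycles}
We will use the following part of the global theory of one-frequency cocycles.

\medskip\noindent
{\bf Theorem C} (Avila \cite{Av}; Avila, Jitomirskaya and Sadel \cite{AJS}).
Let $A:\T\to\C^{2\times2}$ be analytic with $\det A\not\equiv0$ and $L_1>L_2$. Then $\omega_\pm\in\Z$, and there is $\delta_0>0$ such that $L_1(y)=L_1+2\pi\omega_\pm y>L_2(y)$ for $0\ls\pm y<\delta_0$. For $0<|y|<\delta_0$ the matrix $A(z)$ is invertible, and there is an invariant splitting $\C^2=\mathcal E^u(z)\oplus\mathcal E^s(z)$ into lines which depend holomorphically on $z$. The norm of $A_n(z)$ on $\mathcal E^s(z)$, divided by its norm on $\mathcal E^u(z)$, tends to $0$ exponentially and locally uniformly.
\medskip

By the uniform subadditive ergodic theorem \cite{Fur} and the continuity of $L_1(y)$ and $L_2(y)$, we have, uniformly on closed substrips of $|y|<\delta_0$,
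\begin{equation}\label{upper}
|A_n(z)|\ls e^{n(L_1(y)+o(1))},\qquad|\det A_n(z)|\ls e^{n(L_1(y)+L_2(y)+o(1))}.
\end{equation}
For \eqref{transfer}, the second bound says that a product of $n$ consecutive $|t_j|$ is at most $e^{n(\mm+o(1))}$. If $\psi$ solves \eqref{jacobi}, then the vectors $\Psi_n=(t_n\psi_n,\psi_{n-1})^\top$ satisfy
\begin{equation}\label{vector_eq}
A(\theta+n\alpha)\Psi_n=t_n\Psi_{n+1},\qquad\det A(\theta+n\alpha)=t_n^2.
\end{equation}

The next result is needed only for Theorem \ref{thm_koch} (ii). It is the Aubry dual form of the reducibility of the Harper cocycle with coupling $1/\lambda$: the solution consists of the Fourier coefficients of a Bloch wave.

\medskip\noindent
{\bf Theorem D} (Eliasson \cite{El}; Avila and Jitomirskaya \cite{AJ}).
Let $\lambda>1$, and let $E$ have a rotation number $\rho$ with $\inf_{j\in\Z}(1+|j|)^K\|2\rho+j\alpha\|>0$ for some $K$. Then \eqref{harper} with $\theta=\rho$ has a non-zero exponentially decaying solution.
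\medskip

Finally, we need some information on the data in Theorem \ref{thm_normal}.

\begin{lem}\label{lem_phases}\leavevmode
\begin{enumerate}
\item[(i)] If $A$ in Theorem \ref{thm_normal} is real, then $(c/|c|)^2=e(\theta_1+\cdots+\theta_\nu+j\alpha)$ for some $j\in\Z$.
\item[(ii)] Let $A$ be given by \eqref{transfer}, with $L>0$ and $\omega\ls1$. Suppose that no $t_n$ vanishes and that \eqref{jacobi} has a non-zero polynomially bounded solution. Then $\nu=2$, and Theorem \ref{thm_normal} holds with $\theta_1=\theta$ and $\theta_2=-\theta$.
\end{enumerate}
\end{lem}

Theorem \ref{thm_normal} and Lemma \ref{lem_phases} are proved in Section \ref{sec_normal}. We first derive the other results from them.

\section{Proofs for the eigenfunctions}

\begin{proof}[Proof of Theorem \ref{thm_eigen}]
We may assume $\psi\neq0$, and we apply Theorem \ref{thm_normal} with the phases $\pm\theta$ from Lemma \ref{lem_phases} (ii). Choose $K\gs1$ and $\gamma>0$ with $\|x+j\alpha\|\gs\gamma j^{-K}$ for $x\in\{0,2\theta\}$ and all $j\gs1$. For every $K'$ we have
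\begin{equation}\label{Delta_orbit}
\Delta_{K'}^+\big(\theta+(n+1)\alpha\big)=\inf_{j\gs1}j^{K'}\|(n+j)\alpha\|\cdot\inf_{j\gs1}j^{K'}\|2\theta+(n+j)\alpha\|.
\end{equation}
For $K'=K$ and $n\gs0$ this is at least $\gamma^2(n+1)^{-2K}$. So we can define
\[
\Xi_{n+1}=\pi_n\,V\big(\theta+(n+1)\alpha\big),\qquad\pi_n=\prod_{j=1}^n\frac{t_j}{d(\theta+j\alpha)}\qquad(n\gs0),
\]
and the factor $V$ grows at most polynomially. By \eqref{def_d},
\[
|\pi_n|=\frac{e^{-nL}Q_n}{P_n(\alpha)P_n(\alpha,2\theta)}.
\]
Lemma \ref{lem_lower} and \eqref{upper} show that $\Xi_n$ decays exponentially. By \eqref{V_eq} it satisfies the recursion \eqref{vector_eq} for $n\gs1$. Hence $\det(\Psi_n,\Xi_n)$ is constant, and it vanishes because $\psi$ is polynomially bounded. Theorem \ref{thm_normal} (iii) gives $\Xi_1\neq0$. After multiplying $\psi$ by a constant, we thus have
\begin{equation}\label{exact}
\Psi_{n+1}=\pi_n\,V\big(\theta+(n+1)\alpha\big),\qquad n\gs0.
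\end{equation}

Let $q=q_k$, $x\in\{0,2\theta\}$ and $j\gs1$. If $\gamma j^{-K}\gs2/q$, then $\|x+(q+j)\alpha\|\gs\gamma j^{-K}/2$. Otherwise $q\ls2j^K/\gamma$, and $\|x+(q+j)\alpha\|\gs\gamma(q+j)^{-K}\gg j^{-K^2}$. By \eqref{Delta_orbit}, all points $\theta+(q_k+1)\alpha$ therefore lie in one set $\{\Delta^+_{K^2}\gs\gamma'\}$ with $\gamma'>0$. They converge to $\theta+\alpha$, so Theorem \ref{thm_normal} (ii) yields
\[
\pi_{q_k}^{-1}\Psi_{q_k+1}\to V(\theta+\alpha)=\Psi_1.
\]
For fixed $n$, the matrices $t_{q_k+n}^{-1}A(\theta+(q_k+n)\alpha)$ converge to the invertible matrix $t_n^{-1}A(\theta+n\alpha)$. Induction in both directions gives $\pi_{q_k}^{-1}\Psi_{q_k+n}\to\Psi_n$ for all $n\in\Z$, and the second component is \eqref{main_limit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_KS}]
Condition \eqref{theta_cond} holds by \eqref{rational_dioph}, and we apply \eqref{main_limit} with $n=0$. If $g<1$, then $\log t-\mm$ is analytic with mean zero, so it equals $\chi(x+\alpha)-\chi(x)$ for an analytic $\chi$. Hence $Q_{F_k}\to1$, which proves (i). For (ii) we also use Lemma \ref{lem_limit} with $x=1/2$, noting that $3$ is a $2$--period for $\phi$. In case (iii) we have
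\[
|t(x)|=\tfrac g2\,|2\sin\pi(x+r)|\,|2\sin\pi(x-r)|,\qquad\mm=\log\tfrac g2.
\]
So $Q_{F_k}$ is the product of the two shifted Sudler products in the statement. For rational $r$, Lemma \ref{lem_limit} applies to both.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_extreme}]
Since $(\psi_{-n})_n$ is also an eigenfunction, it suffices to consider $n\gs1$. Write $P_n=P_n(\alpha)$ and $\varrho_K(n)=\inf_{j\gs1}j^K\|(n+j)\alpha\|$. With $\psi$ normalized as in \eqref{exact}, we get from \eqref{Delta_orbit} and Theorem \ref{thm_normal} (ii) that
\begin{equation}\label{eta_formula}
\lambda^n|\Psi_{n+1}|=\frac{|V((n+1)\alpha)|}{P_n^2}\ll_K\frac1{(\varrho_K(n)P_n)^2}.
\end{equation}
We claim that for all $n,j\gs1$, with $C_0$ from \eqref{lubinsky},
\begin{equation}\label{key}
j^{C_0}\|(n+j)\alpha\|\gg\min\{1,P_{n+j}/P_n\}.
\end{equation}
Put $x=(n+j)\alpha$. The claim is trivial if $\|x\|>j^{-2}$. Otherwise we read the product backwards and use $\|i\alpha\|\gg1/i$ to get
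\[
\frac{P_{n+j}}{P_n}=|2\sin\pi x|\prod_{i=1}^{j-1}|2\sin\pi(i\alpha-x)|\ll\|x\|\,P_{j-1}\prod_{i=1}^{j-1}\big(1+\Oh(i\|x\|)\big)\ll j^{C_0}\|x\|.
\]

Assume that $\inf_NP_N>0$. Then \eqref{key} gives
\begin{equation}\label{key2}
j^{C_0}\|(n+j)\alpha\|\,P_n\gg1,
\end{equation}
and \eqref{eta_formula} with $K=C_0$ shows that $\psi_n=\Oh(\lambda^{-n})$.

Conversely, assume $\psi_n=\Oh(\lambda^{-n})$ and let $N\gs1$. By \eqref{lubinsky} there is an $n\gs1$ which minimizes $P_n(N+n)^{C_0+1}$. It satisfies $P_n\ll P_N$, and $P_{n+j}/P_n\gg j^{-C_0-1}$ for all $j\gs1$. By \eqref{key} we have $\varrho_K(n)\gs\gamma$ for $K=2C_0+1$ and some $\gamma>0$ independent of $N$. On the compact set $\{x\in\T:\Delta_K^+(x)\gs\gamma^2\}$ the function $V$ is continuous and has no zero. So the equality in \eqref{eta_formula} gives $P_n\gg1$, and hence $P_N\gg1$. This proves (i).

The first claim in (ii) now follows from Theorem A, and the value of the limit along $q_k$ follows from Theorem \ref{thm_eigen}. It remains to bound the upper limit for $b\ls5$. Put $K=C_0+1$ and let $n$ run through a sequence with $\|n\alpha\|\to0$. Passing to a subsequence, we may assume that we are in one of two cases.
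\begin{itemize}
\item Case 1: $\varrho_K(n)\gg1$. Then $V((n+1)\alpha)\to V(\alpha)=\Psi_1$ by continuity. Thus $\lambda^n|\psi_n|=(|\psi_0|+o(1))P_n^{-2}$, and $\liminf P_n\gs C_b$ by Theorem A.
\item Case 2: $\varrho_K(n)\to0$. Choose $j=j(n)$ with $j^K\|(n+j)\alpha\|\ls2\varrho_K(n)$. Since $\|n\alpha\|\to0$, we have $j\to\infty$. By \eqref{key2}, $\varrho_K(n)P_n\gg j$, so $\lambda^n\psi_n\to0$ by \eqref{eta_formula}.\qedhere
\end{itemize}
\end{proof}

\section{Proofs for the transfer matrices}

\begin{proof}[Proof of Theorem \ref{thm_koch}]
(i) Choose $M$ such that $x$ and all $\theta_i$ lie in $\frac1M(\Z+\Z\alpha)$, and let $J$ be an even $2M$--period. We fix a residue class of $k$ and write $p=p_k$, $q=q_k$. Then
\[
e^{-qL_1}d_q\Big(x+\frac\varepsilon q\Big)=\Big(\frac c{|c|}\Big)^qe\Big(-\omega\Big(qx+\varepsilon+\frac{q(q-1)}2\alpha\Big)\Big)\prod_{i=1}^\nu\prod_{j=1}^q\ell\Big(x-\alpha-\theta_i+j\alpha+\frac\varepsilon q\Big).
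\]
In the notation of Lemma \ref{lem_limit}, each inner product has the form $G_k(\varepsilon)$ if $k$ is even, and $\overline{G_k(-\bar\varepsilon)}$ if $k$ is odd. So it converges. Since $q\alpha=p+(-1)^k\kappa_k/q$, the numbers $q(q-1)\alpha/2$ and $qx'$ converge modulo $1$ for every $x'\in\frac1{2M}(\Z+\Z\alpha)$. By Lemma \ref{lem_phases} (i), $(c/|c|)^q$ therefore converges to a square root of $\lim e(q\sum\theta_i)$. Altogether,
\begin{equation}\label{scalar_limit}
e^{-qL_1}d_q(x+\varepsilon/q)\to G(\varepsilon)
\end{equation}
locally uniformly, with $G$ as described in the theorem.

By \eqref{rational_dioph} there is $\gamma>0$ with $\|x+j\alpha-\theta_i\|\gs2\gamma(1+|j|)^{-1}$ for all $i$ and all $j\in\Z$. Consider the discs of radius $\gamma(1+|j|)^{-3}$ around the points $\theta_i-j\alpha$. Outside these discs, $\Delta_3^\pm\gg1$. Fix $R>0$. A disc which comes within $(R+2)/q$ of $x$ has $|j|\gg q$, so the radii of all such discs have sum $\Oh(q^{-2})$. For large $k$ we can thus find $R_k\in[R,R+1]$ such that for $|\varepsilon|=R_k$ both $z=x+\varepsilon/q$ and $z+q\alpha$ avoid all the discs.

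Uniformly on these circles, $B(z)$ and $B(z+q\alpha)$ tend to $B(x)$ by Theorem \ref{thm_normal} (ii). Moreover, $|\det A_q(z)/d_q(z)|\ls e^{q(L_2+o(1))}$ by \eqref{upper} and Lemma \ref{lem_lower}. Now \eqref{diagonal} and \eqref{scalar_limit} show that
\[
e^{-qL_1}A_q(x+\varepsilon/q)-G(\varepsilon)U(x)S(x)\to0
\]
uniformly for $|\varepsilon|=R_k$. By the maximum principle, the same holds for $|\varepsilon|\ls R$.

(ii) Theorem D applies by \eqref{rational_dioph}. Hence $L_1=\log\lambda$, and by Lemma \ref{lem_phases} (ii) we may use the phases $\pm\rho$. The argument in \eqref{symmetric} equals
\[
x+\frac{\varepsilon-(-1)^k\kappa_k/2}{q_k},\qquad x=\frac{\alpha-p_k}{2}.
\]
Along a residue class modulo an even $2$--period, $x$ is constant modulo $1$ and $(-1)^k\kappa_k$ converges. Also $x\mp\rho\notin\Z+\Z\alpha$, because $2\rho\notin\Z+\Z\alpha$. So (i) applies, and the sign of $G$ can be absorbed into the constant matrix.
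\end{proof}

\section{Proofs of Theorem \ref{thm_normal} and Lemma \ref{lem_phases}}\label{sec_normal}

We will show that the zeros of an entry of $A_n$ lie along $\nu$ orbits of the rotation, up to errors which are noticeable only near the two ends of the orbit segments. We first set up a language for this.

A \emph{divisor} is a finite formal sum $X=\sum_zX(z)[z]$ of points of $\C/\Z$ with integer coefficients. Its degree is $\sum X(z)$ and its mass is $\sum|X(z)|$, and $X\gs0$ means that all coefficients are non-negative. We put $T[z]=[z-\alpha]$. If a function $f$ has divisor $X$, then $f(\cdot+\alpha)$ has divisor $TX$.

All sequences of divisors below are defined for large $m$ and have polynomially bounded mass. We write $X_m\sim Y_m$ if $X_m-Y_m=\sum_j([z_j]-[z_j'])$ with $\sum_j\|z_j-z_j'\|$ negligible. For $X_m,Y_m\gs0$, following the chains of pairs shows that this is equivalent to the existence of a bijection between the points of $X_m$ and $Y_m$, counted with multiplicity, with negligible displacement. We write $X_m\approx Y_m$ if $X_m-Y_m\sim(1-T)W_m$ for some sequence $W_m$. Both are equivalence relations, and $T^{k_m}X_m\approx X_m$ for polynomially bounded integers $k_m$.

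\begin{lem}\label{lem_rigid}\leavevmode
\begin{enumerate}
\item[(i)] For each $m$, consider a family of divisors of polynomially bounded total mass. Suppose that they satisfy some relations $X\sim TY$ with uniformly negligible errors, where $X$ and $Y$ are signed sums of boundedly many members of the family. Then the points can be moved by negligible distances so that all these relations become equalities, and so that two new points on the same orbit differ by $k\alpha$ with polynomially bounded $k$.
\item[(ii)] If $(1-T)X_m\sim0$, then $X_m\sim0$.
\item[(iii)] We have $\sum_{i=1}^\nu[z_{i,m}]\approx\sum_{i=1}^\nu[z'_{i,m}]$ if and only if, after renumbering for each $m$, there are polynomially bounded integers $k_{i,m}$ such that $\|z_{i,m}-z'_{i,m}-k_{i,m}\alpha\|$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $z_1,\ldots,z_R$ be all the points, listed with multiplicity. After moving negative terms to the other side, each relation is a bijection between points of the form $z_i$ or $z_i-\alpha$. It thus consists of inequalities $\|z_i-z_j-k\alpha\|\ls\epsilon_m$ with $|k|\ls1$, where $\epsilon_m>0$ is negligible. We regard each inequality as an oriented edge with label $k$. If the labels along a simple cycle add up to $l$, then $|l|\ls R$ and $\|l\alpha\|\ls R\epsilon_m<\gamma_0R^{-\tau}$ for large $m$, so $l=0$.

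Choose a root $z_r$ in each connected component. Replace every other point of the component by $z_r+l\alpha$, where $l$ is the sum of the labels along a path from the root. This makes all edges exact and moves each point by at most $R\epsilon_m$. Two new points of one component differ by $k\alpha$ with $|k|<R$. Finally, translate the components by distances less than $\epsilon_m$ so that they lie on different orbits.

(ii) By (i) we may assume $(1-T)X_m=0$. A finite divisor invariant under $T$ is zero.

(iii) The condition is clearly sufficient. For the converse we make the relation exact by (i). A divisor $(1-T)W$ has degree zero on each orbit, so each orbit then contains equally many points of the two sides.
\end{proof}

\subsection*{Proof overview}
Fix $0<\delta<\min\{\delta_0,1/2\}$, with $\delta_0$ from Theorem C. We choose a unit column vector $\va$ and a unit row vector $\vb$. All conditions imposed on them below hold for almost every pair $(\va,\vb)$. Put $f_n(z)=\vb A_n(z)\va$, let $Z_n$ be the divisor of zeros of $f_n$ in $|y|<\delta$, and let
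\[
D_n=Z_n-TZ_{n-1}
\]
be the divisor of $f_n(z)/f_{n-1}(z+\alpha)$. We call a fixed divisor $\Theta=\sum_{i=1}^\nu[\theta_i]$ \emph{admissible} if $D_m\approx\Theta$. The proof has seven steps.
\begin{itemize}
\item Step 1: For large $n$ we have $\deg D_n=\nu$, and $\sum_zZ_n(z)|\im z|=o(n)$. In a fixed neighbourhood of the lines $y=\pm\delta$, the function $f_n$ has no zeros and $f_n(z)/f_{n-1}(z+\alpha)$ converges uniformly to a zero-free function $\mu$.
\item Step 2: For all $K,\varepsilon>0$ and large $n$, we have $|f_n(z)|\gs e^{n(L_1(y)-\varepsilon)}$ at every $z$ with $|y|\ls\delta$ whose distance from $Z_n$ is at least $n^{-K}$.
\item Step 3: $D_{n+1}\sim D_n$.
\item Step 4: $D_m\sim\Lambda_m+(1-T)X_m$ with $\Lambda_m\gs0$ and $X_m\gs0$.
\item Step 5: Admissible divisors exist, and their points are real.
\item Step 6: For every admissible $\Theta$ there are $d$ and $S$ as in Theorem \ref{thm_normal}.
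\item Step 7: There is a matching vector $U$.
\end{itemize}
In particular, Theorem \ref{thm_normal} holds with the points of \emph{any} admissible divisor as phases.

\subsection*{Proof of Step 1}
Let $s(z)$ be the row vector with kernel $\mathcal E^s(z)$ and $s(z)\va=1$, and let $u(z)\in\mathcal E^u(z)$ satisfy $\vb u(z)=1$. An analytic curve has measure zero in the complex projective line. So for almost every $(\va,\vb)$ the functions $s$ and $u$ are meromorphic for $0<|y|<\delta_0$, without poles on the lines $y=\pm\delta$. Define $\mu$ by
\[
s(z+\alpha)A(z)=\mu(z)s(z),
\]
and put $\mu_n(z)=\prod_{j=0}^{n-1}\mu(z+j\alpha)$. The projection onto $\mathcal E^u$ along $\mathcal E^s$ is $\Pi=us/(su)$, and
\[
A_n(z)\Pi(z)=\Pi(z+n\alpha)A_n(z)=\frac{\mu_n(z)}{(su)(z+n\alpha)}\,u(z+n\alpha)s(z).
\]
Near a horizontal line which contains no pole of $s$ or $u$, the functions $\mu$ and $su$ are holomorphic and zero-free, and Theorem C gives uniformly
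\[
f_n(z)=\frac{\mu_n(z)}{(su)(z+n\alpha)}\,(1+o(1)).
\]
This proves the claims near $y=\pm\delta$.

On such lines $\int_\T\log|\mu(x+iy)|\,dx=L_1(y)$. The derivative of this integral in $y$ is $-2\pi$ times the winding number, so $\mu$ has winding number $-\omega_\pm$ for $\pm y>0$. By the argument principle, if the lines $y=\pm\delta'$ contain no poles, then for large $n$ the number of zeros of $f_n$ between them is $\nu n$ plus a constant depending on $\delta'$. Taking $\delta'=\delta$ gives $\deg D_n=\nu$. Taking $\delta'$ arbitrarily small shows that only $\Oh_{\delta'}(1)$ points of $Z_n$ have $|y|\gs\delta'$, which gives the remaining claim.

\subsection*{Proof of Step 2}
We first find many points where $f_n$ is large. Let $r=\lfloor\sqrt n\rfloor$. By subadditivity, every horizontal line contains a point $z$ with $|A_{n+r}(z)|\gs e^{(n+r)L_1(y)}$. Then $|A_n(z+j\alpha)|\gs e^{nL_1(y)-\Oh(r)}$ for $0\ls j\ls r$. We do this on lines at distance $1/n$ from each other and use the discrepancy bound. For large $n$ we obtain a set $\mathcal W_n$ of at most $n^2$ points, which is $\varrho$--dense in $|y|\ls\delta$ with $\varrho=n^{-\sigma/3}$, and on which $|A_n|\gs e^{n(L_1(y)-o(1))}$.

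For a fixed matrix $M$ and independent uniformly distributed unit vectors, the probability that $|\vb M\va|<n^{-4}|M|$ is $\Oh(n^{-4})$. Indeed, one of the two multiplications would have to lose a factor $n^{-2}$. By the Borel--Cantelli lemma, almost every $(\va,\vb)$ satisfies
\[
|f_n(w)|\gs e^{n(L_1(\im w)-o(1))}\qquad\text{for all }w\in\mathcal W_n.
\]

Now let $z$ be as in the claim, choose $w\in\mathcal W_n$ with $|z-w|\ls\varrho$, and let $\varepsilon'>0$. Put $H=e^{n(L_1(\im w)+\varepsilon')}$. By \eqref{upper} there is $r_0=r_0(\varepsilon')>0$ such that, for large $n$, we have $|f_n|\ls H$ on the disc of radius $r_0$ around $w$, while $|f_n(w)|\gs He^{-2\varepsilon'n}$. By Jensen's formula, the number of zeros of $f_n$ within $2\varrho$ of $w$ is at most
\[
\frac{2\varepsilon'n}{\log(r_0/(2\varrho))}\ls\frac{7\varepsilon'n}{\sigma\log n}.
\]
On the disc of radius $2\varrho$ we write $f_n/H$ as a Blaschke product times a zero-free function $f^*$. Then $|f^*|\ls1$ and $|f^*(w)|\gs e^{-2\varepsilon'n}$, so Harnack's inequality gives $|f^*(z)|\gs e^{-6\varepsilon'n}$. Each Blaschke factor has modulus at least $n^{-K}/(4\varrho)\gs n^{-K}$ at $z$. Hence $|f_n(z)|\gs He^{-(6+7K/\sigma)\varepsilon'n}$, and it remains to take $\varepsilon'$ small.

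\subsection*{Proof of Step 3}
Let $H_1(z)=f_{n+1}(z)f_{n-1}(z+\alpha)$ and $H_2(z)=f_n(z)f_n(z+\alpha)$. Their difference is a $2\times2$ determinant:
\[
H_1(z)-H_2(z)=\det\left(\begin{pmatrix}\vb\\ \vb A(z+n\alpha)\end{pmatrix}A_{n-1}(z+\alpha)\,\big(\va,\;A(z)\va\big)\right).
\]
By \eqref{upper} it is at most $e^{n(L_1(y)+L_2(y)+o(1))}$ in modulus. Fix $K\gs2$ and remove from the strip $|y|\ls\delta$ the discs of radius $n^{-K}$ around the zeros of $H_2$. Since $L_1(y)>L_2(y)$, Step 2 gives $|H_1-H_2|<|H_2|$ on the remaining set for large $n$. So all zeros of $H_1$ in the strip lie in these discs. By Rouch\'e's theorem, $H_1$ and $H_2$ have equally many zeros in each component of the union of the discs. The components have diameter $\Oh(n^{1-K})$. As $K$ is arbitrary,
\[
Z_{n+1}+TZ_{n-1}\sim Z_n+TZ_n,
\]
which is the claim.

\subsection*{Proof of Step 4}
We apply Lemma \ref{lem_rigid} (i) to the divisors $Z_n$ with $m-1\ls n\ls m^2$ and the relations of Step 3. This gives divisors $Z_n'\gs0$ such that $D'=Z_n'-TZ_{n-1}'$ is the same for all $m\ls n\ls m^2$, and $D'\sim D_m$. Define
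\[
\xi(z)=\sum_{j\gs0}D'(z+j\alpha).
\]
We claim that $\xi\gs0$. For $1\ls r\ls m^2-m$ we have $Z'_{m+r}=\sum_{j=0}^{r-1}T^jD'+T^rZ_m'$, and therefore
\[
0\ls Z'_{m+r}(z)=\xi(z)-\xi(z+r\alpha)+Z_m'(z+r\alpha).
\]
Since $Z_m'$ has only $\Oh(m)$ points, for every $z$ we can choose $r$ such that the last term vanishes. Then $\xi(z)\gs\xi(z+r\alpha)$. Repeating this and using that $\xi(z+j\alpha)=0$ for large $j$, we get $\xi(z)\gs0$.

On each orbit which meets the support of $D'$, let $z_0$ be the first point of the support. The other points of the support on this orbit are $z_0+j\alpha$ with $j\gs1$ polynomially bounded. Summing over these orbits, put
\[
\Lambda_m=\sum_{z_0}\xi(z_0)[z_0],\qquad X_m=\sum_{z_0}\sum_{j\gs1}\xi(z_0+j\alpha)[z_0+j\alpha].
\]
Both divisors are non-negative and have polynomially bounded mass. Since $D'(z)=\xi(z)-\xi(z+\alpha)$, we have $D'=\Lambda_m+(1-T)X_m$. Note that $\deg\Lambda_m=\nu$, and that by Step 1 the points of $X_m$ stay in a closed substrip of $|y|<\delta$.

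\subsection*{Proof of Step 5}
By Steps 3 and 4 we have $\Lambda_{m+1}\approx\Lambda_m$. Using Lemma \ref{lem_rigid} (iii), we number the points $z_{i,m}$ of $\Lambda_m$ inductively so that $\|z_{i,m+1}-z_{i,m}-k_{i,m}\alpha\|$ is negligible, with polynomially bounded $k_{i,m}$. Then $z_{i,m}-\alpha\sum_{l<m}k_{i,l}$ converges in $\C/\Z$ to a point $\theta_i$, with negligible error. The sums $\sum_{l<m}k_{i,l}$ are still polynomially bounded. Hence $\Theta=\sum[\theta_i]\approx\Lambda_m\approx D_m$.

Now let $\Theta$ be any admissible divisor. The function $|\im z|$ is Lipschitz and invariant under the rotation. Therefore
\[
\sum_zZ_m(z)|\im z|-\sum_zZ_{m-1}(z)|\im z|=\sum_zD_m(z)|\im z|\to\sum_{i=1}^\nu|\im\theta_i|.
\]
By Step 1 this limit is zero.

\subsection*{Proof of Step 6}
Let $\Theta$ be admissible. By Lemma \ref{lem_rigid} (iii) we have $\Lambda_m\sim\sum_iT^{k_{i,m}}[\theta_i]$ with $|k_{i,m}|\ls n_m:=m^C$ for some integer $C\gs1$. Since $T^k=T^{n_m}+(1-T)\sum_{k\ls j<n_m}T^j$, Step 4 gives
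\[
D_m\sim T^{n_m}\Theta+(1-T)Y_m,\qquad Y_m=X_m+\sum_{i=1}^\nu\sum_{k_{i,m}\ls j<n_m}T^j[\theta_i]\gs0.
\]
We subtract this relation from the one for $m+1$. Step 3 and Lemma \ref{lem_rigid} (ii) yield
\[
Y_{m+1}\sim Y_m+\sum_{n_m\ls j<n_{m+1}}T^j\Theta.
\]
Both sides are non-negative, so their points can be paired with negligible displacement. Starting at a large index $m_0$, we follow every point through these pairings. It converges, and at stage $m$ its distance from the limit is negligible. Let $\zeta_1,\ldots,\zeta_I$ be the limits of the points of $Y_{m_0}$. For $j\gs j_0:=n_{m_0}$ let $\zeta_{i,j}$ be the limit of the point which enters as $\theta_i-j\alpha$. Since $n_m$ is a power of $m$,
\begin{equation}\label{zeros_close}
\|\zeta_{i,j}-(\theta_i-j\alpha)\|\quad\text{is negligible in }j.
\end{equation}
Moreover,
\begin{equation}\label{W_m}
D_m\sim\Theta+(1-T)W_m,\qquad W_m=\sum_{l=1}^I[\zeta_l]+\sum_{i=1}^\nu\sum_{j_0\ls j<n_m}[\zeta_{i,j}]-\sum_{0\ls j<n_m}T^j\Theta,
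\end{equation}
and all points involved lie in a closed substrip of $|y|<\delta$.

For a divisor $X$ write $\Phi_X(z)=\prod_w\ell(z-w)^{X(w)}$. By \eqref{zeros_close}, the functions $\Phi_{W_m}$ converge locally uniformly off the real line to
\[
\Phi(z)=\prod_{l=1}^I\ell(z-\zeta_l)\prod_{i=1}^\nu\Bigg(\prod_{0\ls j<j_0}\frac1{\ell(z+j\alpha-\theta_i)}\prod_{j\gs j_0}\frac{\ell(z-\zeta_{i,j})}{\ell(z+j\alpha-\theta_i)}\Bigg).
\]
The function $f_m(z)/\big(f_{m-1}(z+\alpha)\Phi_{D_m}(z)\big)$ is holomorphic and zero-free for $|y|\ls\delta$. By Step 1 and \eqref{W_m}, it converges uniformly near the two boundary lines to the zero-free function
\begin{equation}\label{quotient}
\frac{\mu(z)\,\Phi(z+\alpha)}{\Phi_\Theta(z)\,\Phi(z)}.
\end{equation}
We apply the maximum principle to the sequence and to its reciprocal. It follows that \eqref{quotient} extends to a holomorphic zero-free function on the \emph{whole} strip $|y|<\delta$. Write it as $c\,e(kz)\exp(\varphi(z))$, with $k\in\Z$ and $\varphi$ periodic of mean zero. As $\alpha$ is Diophantine, $\varphi(z)=\chi(z)-\chi(z+\alpha)$ with $\chi$ periodic and holomorphic for $|y|<\delta$. Put
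\[
d(z)=c\,e(kz)\Phi_\Theta(z),\qquad h=\exp(\chi)\,\Phi,\qquad S=hs.
\]
Then $\mu(z)h(z+\alpha)=d(z)h(z)$, and hence $S(z+\alpha)A(z)=d(z)S(z)$. Comparing the means of $\log|\mu|$ and $\log|d|$ on lines with $y>0$ gives $|c|=e^{L_1}$ and $k=-\omega_+$. So $d$ has the form \eqref{def_d}.

We turn to (ii). For $r\gs0$ we have
\begin{equation}\label{components}
S(z)A_r(z-r\alpha)\va=d_r(z-r\alpha)h(z-r\alpha).
\end{equation}
The factor $d_r$ cancels the denominators $\ell(z+j\alpha-\theta_i)$ with $j<0$. So on a smaller strip the right-hand side is a bounded holomorphic function times a product over $1\ls i\ls\nu$ and $j\gs0$ of meromorphic factors of the form
\[
1+\Oh\Big(\frac{\epsilon_j}{\|z+j\alpha-\theta_i\|}\Big),\qquad\epsilon_j\text{ negligible}.
\]
This product converges uniformly on each set $\{\Delta_K^+\gs\gamma\}$, and it is $\Oh(1/\Delta_K^+)$ by Lemma \ref{lem_product}.

The eigendirections of the non-scalar matrices $A(x)$, $x\in\T$, lie on countably many analytic arcs. We may thus assume that $\va$ is not among them. Since $L_1>L_2$, the matrix $A(x)$ is scalar for only finitely many $x$. Given $x\in\T$, let $r\gs1$ be minimal such that $A(x-r\alpha)$ is not scalar. As $A$ does not vanish, $A_r(x-r\alpha)$ is a non-zero multiple of $A(x-r\alpha)$. Hence $\va$ and $A_r(z-r\alpha)\va$ are linearly independent for $z$ near $x$. We can then solve the equations \eqref{components} with indices $0$ and $r$ for $S(z)$, with holomorphic coefficients. By compactness, $S$ is holomorphic off the real line and satisfies (ii) on some smaller strip. Since $\Delta_K^+(x+iy)\gs\Delta_K^+(x)$, its values at real points are vertical limits. So they do not depend on the choices made, and they satisfy the functional equation.

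For (iii), suppose $S(x)=0$. The functional equation gives $S(x+n\alpha)=0$, and so $\Phi(x+n\alpha)=0$, for all $n\gs0$. The product $\Phi$ converges absolutely at these points, so each of them is one of the $\zeta_l$ or $\zeta_{i,j}$. For every $M$, counting gives an $n\ls I+\nu M$ such that $x+n\alpha=\zeta_{i,j}$ with $j\gs M$. Then $n+j\ll j$, and $\|x+(n+j)\alpha-\theta_i\|$ is negligible in $j$ by \eqref{zeros_close}. For large $M$ this contradicts $\Delta_K^+(x)>0$.

\subsection*{Proof of Step 7}
Consider the transposed matrix $A^\top$ over the rotation by $-\alpha$, with the vectors $(\vb^\top,\va^\top)$. Its iterates are $A_n(z-(n-1)\alpha)^\top$, so it has the same functions $L_1(y)$ and $L_2(y)$. We may assume that the pair $(\va,\vb)$ satisfies our conditions for this cocycle too. The operator $T$ is replaced by $T^{-1}$, which does not change the relation $\approx$. The divisor $Z_n$ is replaced by $T^{1-n}Z_n$, and $D_n$ by
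\[
T^{1-n}(Z_n-Z_{n-1})\approx D_n.
\]
So the same $\Theta$ is admissible, and Step 6 yields a row vector $\tilde S$ and a constant $\tilde c$. The vector $\tilde U(z)=\tilde S(z-\alpha)^\top$ satisfies (ii) with $\Delta_K^-$, and
\[
A(z)\tilde U(z)=\frac{\tilde c}{c}\,d(z)\,\tilde U(z+\alpha).
\]
In particular it grows at the rate $L_1(y)$, so it is not a section of $\mathcal E^s$. Hence $w=S\tilde U$ does not vanish identically on either half of the strip.

We have $w(z+\alpha)=(c/\tilde c)\,w(z)$. Fourier expansion shows that $c/\tilde c=e(j\alpha)$ for a unique $j\in\Z$, and that $w(z)=w_\pm e(jz)$ for $\pm y>0$. By (ii), $w$ is continuous on a vertical segment through any real point with $\Delta_2^+\Delta_2^->0$. Therefore $w_+=w_-$, and $U=\tilde U/w$ has all the required properties. This completes the proof of Theorem \ref{thm_normal}.\qed

\subsection*{Proof of Lemma \ref{lem_phases}}
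We begin with an observation. Let $S'\not\equiv0$ be a periodic holomorphic row vector on the upper half of the strip with
\[
S'(z+\alpha)A(z)=d'(z)S'(z),\qquad d'=c'\exp(\varphi)\,d,
\]
where $|c'|=1$ and $\varphi$ is periodic and holomorphic with mean zero. We claim that
\begin{equation}\label{observation}
c'=e(j\alpha)\quad\text{for some }j\in\Z.
\end{equation}
If $S'U\equiv0$, then $S'V\not\equiv0$, and \eqref{V_eq} would force the mean of $\log|d'|$ to be $L_2(y)$ instead of $L_1(y)$. So $w=S'U\not\equiv0$, and $w(z+\alpha)/w(z)=c'\exp(\varphi(z))$. On a horizontal line without zeros we write $w=e(jz)\exp(\chi)$ with periodic $\chi$. Taking the mean of the logarithm gives \eqref{observation}.

(i) If $A$ is real, then $\nu=2\omega$, and we can take $S'(z)=\overline{S(\bar z)}$. Here
\[
d'(z)=\overline{d(\bar z)}=\frac{\bar c}{c}\,e(\theta_1+\cdots+\theta_\nu)\,d(z),
\]
and \eqref{observation} is the claim.

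(ii) We have to show that $[\theta]+[-\theta]$ is admissible. Let $\Theta$ be any admissible divisor. As in \cite{J}, the solution $\psi$ forces many small values of $f_n$. Let $n/3\ls k\ls2n/3$, and fix a vector $\Psi'$ with $\det(\Psi_0,\Psi')=1$. Write $A_k(\theta-k\alpha)\va=c_1\Psi_0+c_2\Psi'$. By \eqref{upper} and \eqref{vector_eq},
\[
|c_1|\ls e^{kL_1+o(n)},\qquad|c_2|=\big|t_{-k}\cdots t_{-1}\det(\Psi_{-k},\va)\big|\ls e^{k\mm+o(n)},
\]
and similarly
\[
|A_{n-k}(\theta)\Psi_0|\ls e^{(n-k)\mm+o(n)},\qquad|A_{n-k}(\theta)\Psi'|\ls e^{(n-k)L_1+o(n)}.
\]
Hence $|f_n(\theta-k\alpha)|\ls e^{n(L_1-L/3+o(1))}$. By Step 2, each of these points $\theta-k\alpha$ is negligibly close to a zero of $f_n$. These zeros are distinct because $\alpha$ is Diophantine.

Write $D_m\sim\Theta+(1-T)W_m$. Let $n=m+r$, where $r$ is a power of $m$ so large that $W_m$ and $Z_m$ have mass $o(r)$. By Step 3,
\[
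Z_n=\sum_{j=0}^{r-1}T^jD_{n-j}+T^rZ_m\sim\sum_{j=0}^{r-1}T^j\Theta+(1-T^r)W_m+T^rZ_m.
\]
So all but $o(n)$ points of $Z_n$ are negligibly close to points $\theta_i-j\alpha$ with $0\ls j<r$. This applies to at least one of the zeros found above. We conclude that $\nu>0$, hence $\nu=2\omega=2$, and that
\begin{equation}\label{one_phase}
[\theta]\approx[\theta_{i(m)}]\qquad\text{for suitable indices }i(m)\in\{1,2\}.
\end{equation}

Finally we use the symmetry. Since $t$ and $v$ are even, the equation for $U$ at the point $-z$ says that
\[
S'(z)=\big(U_1(\alpha-z),\;-t(z-\alpha/2)^2\,U_2(\alpha-z)\big)
\]
satisfies $S'(z+\alpha)A(z)=d(-z)S'(z)$. For $y>0$ we have
\[
\frac{d(-z)}{d(z)}=e(-\theta_1-\theta_2)\prod_{i=1}^2\frac{\ell(z+\theta_i)}{\ell(z-\theta_i)},
\]
and $\log\ell(z)=-\sum_{j\gs1}e(jz)/j$ has mean zero. By \eqref{observation}, $\theta_1+\theta_2\in\Z+\Z\alpha$. Together with \eqref{one_phase} and Lemma \ref{lem_rigid} (iii), this gives $[\theta]+[-\theta]\approx\Theta\approx D_m$. So $[\theta]+[-\theta]$ is admissible, and Steps 6 and 7 apply to it.\qed

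\end{document}
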